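\documentclass[11pt,a4paper,reqno]{amsart}
\title{Hollow intervals and strata of $k$-differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\arabic*{$^\circ$}.}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Str}{\Omega^k(\mu)}
\newcommand{\PT}{\mathcal{P}^k(\mu)}
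\newcommand{\tM}{\widetilde{M}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\surf}{\mathbf{S}}
\newcommand{\Stab}{\operatorname{Stab}^\circ}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We study Kontsevich's conjecture that strata of quadratic differentials are
aspherical, together with its analogue for $k$-differentials.
For every $k\geq2$ and every choice of orders of zeros and poles in genus at
least four, we show that the stratum has a primitive component which is not
aspherical. We deduce that, in genus at least five, a primitive component is
aspherical if and only if it is hyperelliptic (for $k=3$, outside the
exceptions to the classification of components).
As an application, we show that the principal component of the space of
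stability conditions on the CY-$3$ category of an unpunctured marked surface
is contractible if and only if the surface has genus zero or is a one-holed
torus with one marked point.

\vskip .3cm
{\parindent=0pt \it Key words:}
quadratic differential, $K(\pi,1)$ conjecture, exchange graph, stability condition
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask when a stratum of $k$-differentials is aspherical.
For $k\geq 1$ and non-zero integers $\mu=(m_1,\ldots,m_n)$ with sum $k(2g-2)$,
the stratum $\Str$ is the orbifold of pairs $(X,\eta)$, where $X$ is a compact
Riemann surface of genus $g$ and $\eta$ is a meromorphic section of
$K_X^{\otimes k}$ whose zeros and poles have orders $\mu$.
Kontsevich-Zorich \cite{KZ1} conjectured that each component of a stratum of
holomorphic $1$-forms is an orbifold $K(\pi,1)$.
The version for quadratic differentials is attributed to Kontsevich in
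\cite[Sec.~1.1.2]{La}, and the question for general $k$ is raised in \cite{CHQY1}.
The quadratic case also matters in representation theory, because
Bridgeland-Smith \cite{BS} identified certain of these strata with quotients
of spaces of stability conditions on Calabi-Yau categories.

The answer is positive in genus zero, for hyperelliptic components and for a
few components of low genus (\cite{LM},\cite{Gi}).
The first negative answers are due to Chen-Huang-Qiu-Yu \cite{CHQY1}, who
showed that strata of genus one with at least four zeros or four poles are not
aspherical. Their proof uses the group law of an elliptic curve to reduce to a
hyperplane arrangement. In \cite{CHQY2}, they went on to disprove the
conjecture for a number of strata of holomorphic $1$-forms.
Here we are concerned with $k\geq2$ and with primitive differentials, that is,
those which are not powers of differentials of lower order.
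We know of no earlier result that decides asphericity for all $\mu$ in any
positive genus.

Our approach resembles King-Qiu's study \cite[Sec.~8--9]{KQ1} of the
exchange graph of hearts in a Calabi-Yau category. Their basic piece is an
interval of hearts, with a unique source and a unique sink. They describe it in
a small category, induce it to the large one without changing its shape and
then move it around by a group of twists. We take three analogous steps inside
Teichm\"uller space. The theorems of
\cite{KQ1} are not used in the proofs.

We start with such an interval for the braid arrangement of type $A_4$ and cut
it by a hyperplane that misses both the source and the sink.
This leaves a `hollow interval', which is a $2$-sphere in a hypersurface of the
Teichm\"uller space $\T_{0,6}$. We write it down explicitly and check that it
meets a real locus exactly once (Proposition~\ref{pp:sphere}).
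The hypersurface is the one used in \cite{CHQY1}, while spheres of this kind go
back to Hattori \cite{Ha} and were detected using real chambers by Yoshinaga \cite{Y}.

Next we induce the hollow interval to a stratum of genus $g$, by plumbing, and
translate it by a lattice of Dehn multitwists (Proposition~\ref{pp:induce}).
This gives a map
\begin{equation}\label{eq:intro}
  S^2\times (S^1)^{d-2}\longrightarrow \PP\Str,
  \qquad d=\dim_\CC\PP\Str=2g+n-3,
\end{equation}
to a primitive component. The difficulty in higher genus is that the sphere
might contract far away from the boundary where it was built. To deal with
this, we use a real locus of Teichm\"uller space, which gives a globally
defined, closed Lagrangian submanifold in a cover of the stratum.
The cycle \eqref{eq:intro} meets it exactly once, which is impossible in an
aspherical space (Proposition~\ref{pp:obstruction}).
The argument needs no knowledge of the fundamental group and applies equally
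to differentials of finite and infinite area.

Our first main result (Theorem~\ref{thm:exist}) is that, for all $k\geq2$,
\emph{every} stratum of genus $g\geq4$ has a primitive component that is not
aspherical, as do many strata of lower genus.
Combining it with the classification of components, we obtain
(Theorem~\ref{thm:class}) that, for a primitive component in genus $g\geq5$,
\[
  \text{aspherical}\iff\text{hyperelliptic}.
\]
When $k=3$, we set aside any exceptional strata in the classification \cite{AA}.
In particular, this decides the asphericity of every stratum of primitive
quadratic differentials of genus at least five.
We also find (Corollary~\ref{cor:principal}) that the principal stratum of
holomorphic quadratic differentials is aspherical only in genus two.
Our results in genus at most four are not a full classification
(see Remark~\ref{rem:open}).

For our second main result (Theorem~\ref{thm:stab}), we return to Calabi-Yau
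categories. Let $\Stab(\surf)$ be the principal component of the space of
stability conditions associated to an unpunctured marked surface $\surf$.
King-Qiu \cite{KQ2} used exchange graphs to prove that it is always simply
connected. We determine when it is contractible: this happens precisely when
$\surf$ has genus zero or is a one-holed torus with one marked point.
The negative answers in genus one already follow from \cite{CHQY1}.

\section{Preliminaries}

Fix $k\geq2$ and non-zero integers $\mu=(m_1,\ldots,m_n)$ with sum $k(2g-2)$,
where $n\geq1$ and $2g+n>2$. In the Teichm\"uller space $\T_{g,n}$, consider the
closed analytic subset
\[
  \PT=\Bigl\{(X,p_1,\ldots,p_n)\in\T_{g,n} \Bigm| \sum m_ip_i\sim kK_X\Bigr\}.
\]
A point of $\PT$ determines a $k$-differential $\eta$ up to scale, and $\PT$ is
an orbifold covering of the projectivised stratum $\PP\Str$.
The differential is \emph{primitive} if it is not the $j$-th power of a
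$(k/j)$-differential for any divisor $j>1$ of $k$. This property is constant on
connected components. Any primitive component $P$ of $\PT$ is a complex
submanifold of $\T_{g,n}$ of dimension
\begin{equation}\label{eq:dim}
  d=2g+n-3
\end{equation}
(\cite[Thm.~1.1]{BCGGM},\cite{Sc}).

An orbifold is \emph{aspherical} if its orbifold universal cover is contractible.
Taking the leading term of $\eta$ at $p_1$ identifies the line $\CC\eta$ with
$(T^*_{p_1}X)^{\otimes(m_1+k)}$. The latter lines form a bundle over the
contractible space $\T_{g,n}$, which is therefore trivial.
Hence the component of $\Str$ corresponding to $P$ is covered by $P\times\CC^*$.
Thus this component, or its projectivisation, is aspherical if and only if $P$ is.

A component of genus $g\geq2$ is \emph{hyperelliptic} if all its curves are
hyperelliptic and the involution preserves the divisor $\sum m_ip_i$.
The following is well known.

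\begin{lemma}\label{lem:hyp}
Hyperelliptic components are aspherical.
\end{lemma}

\begin{proof}
The fixed loci in $\T_{g,n}$ of the hyperelliptic mapping classes (which may
permute the marked points) are closed, disjoint and locally finite.
So $P$ lies in one of them, which is the Teichm\"uller space of a marked sphere
and hence contractible. On this locus $D=\sum m_ip_i$ is invariant under the
involution, so $2D\sim 2kK_X$. The $2$-torsion class $D-kK_X$ varies
continuously and vanishes on $P$. Hence $P$ is the whole locus.
\end{proof}

We will need the following part of the classification of components.

\begin{theorem}\label{thm:components}
Suppose that $g\geq5$.
\begin{enumerate}
\item {\rm(Lanneau \cite{La}, Chen-Gendron \cite{CG})}
If $k=2$, then $\Str$ has at most one primitive non-hyperelliptic component.
\item {\rm(Apisa-Aygun \cite{AA})}
Suppose that $k\geq4$, or that $k=3$ and $\mu$ is not among the explicit
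exceptions in \cite{AA}. Then $\Str$ has at most two primitive
non-hyperelliptic components if $k$ is odd and all $m_i$ are even,
and at most one otherwise.
\end{enumerate}
\end{theorem}

Finally, for a smooth simple closed curve $c$ in $X$ avoiding the $p_i$, let
$\wind(c)\in\ZZ$ be the winding number about $0$ of the function $\eta(c')$,
obtained by evaluating $\eta$ on the tangent vector. If $\eta$ is a $j$-th power,
then $j$ divides all these numbers. If $k$ is odd and all $m_i$ are even, then
$\wind(c)+1$ mod $2$ defines a quadratic form on $H_1(X;\ZZ/2)$ (\cite{J}).
Its \emph{Arf invariant} is
\begin{equation}\label{eq:arf}
  \sum_{i=1}^g\bigl(\wind(\mathsf a_i)+1\bigr)\bigl(\wind(\mathsf b_i)+1\bigr)\pmod 2,
\end{equation}
for any geometric symplectic basis $\{\mathsf a_i,\mathsf b_i\}$, and is
constant on each component of $\Str$.

\section{Hollow intervals}\label{sec:hollow}

The hyperplanes $q_j=0$ and $q_j=q_l$ in $\CC^4$ form the braid arrangement of
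type $A_4$. Let $M$ be its projectivised complement. Normalising $q_1=1$, we
regard $M$ as the moduli space of six points $(0,q_1,\ldots,q_4,\infty)$ on
$\PP^1$, so that its universal cover $\tM$ is $\T_{0,6}$.
Fix integers $w_1,\ldots,w_4$, which are all positive or all negative, and set
\[
  s(q)=\sum_{j=1}^4 w_jq_j,\qquad \tB=\{q\in\tM \mid s(q)=0\}.
\]

The construction is motivated as follows. Choose real numbers
$0<\alpha_1<\cdots<\alpha_4$ with $\sum|w_j|\alpha_j=1$, and let $C$ be the real
chamber containing $\alpha$. The adjacency graph of chambers, oriented away from
$C$, has a unique source $C$ and a unique sink $-C$. It is the CY-$2$ counterpart
of the interval between a heart and its shift in \cite{KQ1}, and it corresponds
to the cell $\{y+i\alpha\mid y\in\RR^4\}$ in the complement of the arrangement
(cf.~\cite{Sa}). The hyperplane $s=0$ misses $C$, $-C$ and this cell.
However, a sphere in the cell can be pushed into the hyperplane.

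\begin{definition}\label{def:hollow}
Identify $S^2$ with
$\{y\in\RR^4 \mid \sum|w_j|y_j=0,\ \sum|w_j|y_j^2=1\}$ and put
\begin{equation}\label{eq:sphere}
  \hat q_j(y)=y_j+i(\alpha_j-y_j^2).
\end{equation}
The \emph{hollow interval} is a lift $\sigma\colon S^2\to\tB$ of the map
$y\mapsto[\hat q(y)]\in M$.
\end{definition}

This is well defined, because $\sum w_j\hat q_j=0$, while $\hat q_j=0$ would force
$\alpha_j=0$ and $\hat q_j=\hat q_l$ would force $\alpha_j=\alpha_l$.

\begin{proposition}\label{pp:sphere}
Complex conjugation on $M$ lifts to an involution $\rho_0$ of $\tM$ such that
$\sigma^{-1}(\tB^{\rho_0})$ is a single point, at which $\sigma$ is transverse to
the fixed locus $\tB^{\rho_0}$ in $\tB$.
\end{proposition}

\begin{proof}
Since $y\neq0$, the point $[\hat q(y)]$ is real if and only if
$\Im\hat q=\lambda y$ for some $\lambda\in\RR$.
This says that $y_j^2+\lambda y_j=\alpha_j$, that is,
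\begin{equation}\label{eq:roots}
  2y_j=-\lambda+\epsilon_j\sqrt{\lambda^2+4\alpha_j},
\end{equation}
where $\epsilon_j=\pm1$ is then the sign of $y_j$. The signs cannot all be equal.
Conversely, fix a non-constant sign vector $\epsilon$ and define $y$ by \eqref{eq:roots}.
Then $\sum|w_j|y_j$ decreases strictly from $+\infty$ to $-\infty$ as $\lambda$ increases.
So it vanishes for a unique $\lambda$, and then
$\sum|w_j|y_j^2=\sum|w_j|\alpha_j=1$.
Thus there is exactly one real point $y^\epsilon\in S^2$ for each non-constant $\epsilon$.

Choose one of them, $y^*$, and let $\rho_0$ be the lift of conjugation that fixes
$\sigma(y^*)$. By \eqref{eq:sphere}, $\hat q_j$ avoids the non-positive imaginary
axis, so it has a continuous argument in $(-\pi/2,3\pi/2)$.
Let $\theta_j\colon\tM\to\RR$ be the branch of $\arg(q_j/q_1)$ with
$\theta_j\circ\sigma=\arg\hat q_j-\arg\hat q_1$.
The function $\theta_j+\theta_j\circ\rho_0$ takes values in $2\pi\ZZ$ and so is
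constant. Hence $\theta_j$ is constant on the fixed locus of $\rho_0$.
On the other hand, at $y^\epsilon$ we have $\hat q_j=(1+i\lambda)y_j$, which gives
\[
  \theta_j(\sigma(y^\epsilon))=\tfrac{\pi}{2}(\epsilon_1-\epsilon_j).
\]
These numbers determine the non-constant vector $\epsilon$.
So $y^*$ is the only point sent to $\tB^{\rho_0}$.

For transversality, suppose that $d\sigma(\dot y)$ is tangent to the fixed locus,
for a tangent vector $\dot y$ at $y=y^*$. Differentiating
$\Im\hat q=\lambda\Re\hat q$, this means that
$(2y_j+\lambda)\dot y_j=-\dot\lambda y_j$ for some $\dot\lambda\in\RR$.
By \eqref{eq:roots}, we get
$\dot y_j=-\dot\lambda|y_j|/\sqrt{\lambda^2+4\alpha_j}$.
As $\sum|w_j|\dot y_j=0$, it follows that $\dot\lambda=0$ and $\dot y=0$.
Since $\tB^{\rho_0}$ has real codimension two in $\tB$, this proves the claim.
\end{proof}

From now on we write $q^*=\sigma(y^*)$.

\section{Lagrangian loci}

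Let $\rho$ be an orientation-reversing mapping class of order two that fixes each
marked point. It acts on $\T_{g,n}$ as an anti-holomorphic involution, replacing a
curve by its conjugate, and it preserves $\PT$. If it has a fixed point in a
primitive component $P$, then $L=P^\rho$ is a submanifold of real dimension $d$,
which is closed as a subset. (It is Lagrangian for the Weil-Petersson form,
although we only need its dimension.)

\begin{proposition}\label{pp:obstruction}
Let $\Lambda\cong\ZZ^{d-2}$ be a group of mapping classes preserving $P$, such that
$\rho\tau\rho=\tau^{-1}$ for all $\tau\in\Lambda$. Let $\Lambda$ act on $\RR^{d-2}$
as a lattice of translations. Suppose that there is a smooth $\Lambda$-equivariant map
\[
  F\colon S^2\times\RR^{d-2}\to P
\]
such that $F^{-1}(L)$ is a single point, at which $F$ is transverse to $L$.
Then $\pi_j(P)\neq0$ for some $2\leq j\leq d$.
\end{proposition}

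\begin{proof}
The mapping class group acts properly discontinuously, so the torsion-free group
$\Lambda$ acts freely and $P\to P/\Lambda$ is a covering of manifolds.
The translate $\tau L$ is the fixed locus of $\tau\rho\tau^{-1}=\tau^2\rho$.
If it meets $L$, then $\tau^2$ has a fixed point and so $\tau=1$.
If it meets a compact set $K$, then $\tau^2(\rho K)$ meets $K$, which happens for
only finitely many $\tau$. Thus the translates of $L$ are disjoint and locally
finite. Their image $\overline L\subset P/\Lambda$ is therefore a submanifold of
real codimension $d$, closed as a subset.

Now $F$ descends to a map $S^2\times(S^1)^{d-2}\to P/\Lambda$, whose mod $2$
intersection number with $\overline L$ is one. Hence it does not extend over the
compact manifold $D^3\times(S^1)^{d-2}$. This manifold is obtained from its
boundary by attaching cells of dimensions $3,\ldots,d+1$. So
$\pi_j(P/\Lambda)=\pi_j(P)$ is non-zero for some $2\leq j\leq d$.
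\end{proof}

\section{Plumbing}

We now give a combinatorial condition under which the hollow interval can be
carried into a stratum. The graphs involved are special cases of the twisted
graphs of \cite{FP} and \cite{BCGGM}.

\subsection{Models}

In a graph with legs, we count each leg as a half-edge.

\begin{definition}\label{def:model}
A \emph{model} is a finite connected graph $G$, with legs and without loops, together
with an integer $\kappa_h$ for each half-edge $h$, subject to the following conditions.
\begin{enumerate}
\item One vertex, the \emph{centre}, has five half-edges $h_0,\ldots,h_4$.
The integers $w_j=\kappa_{h_j}-k$ have sum zero, and $w_1,\ldots,w_4$ are all
positive or all negative.
\item Every other vertex is trivalent, with $\sum\kappa_h=k$.
For each edge $\{h,h'\}$, we have $\kappa_h+\kappa_{h'}=0$.
\item The edges with $\kappa_h=0$ contain no cycle. Moreover, there is a real
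function $\hgt$ on the vertices such that $\hgt(v)-\hgt(v')$ has the same sign
(positive, negative or zero) as $\kappa_h$, whenever $h$ is the half at $v$ of an
edge joining $v$ to $v'$.
\item The integers $\kappa_h$, together with $k$, have no common factor.
\end{enumerate}
The \emph{order} of a leg $h$ is $\kappa_h-k$, and the \emph{type} of $G$ is the
list of orders of its legs.
\end{definition}

For the rest of this section, let $G$ be a model of type $\mu$.
Summing over the vertices gives $\sum m_i=2k\,b_1(G)$, so $b_1(G)=g-1$.
Form a graph $\hG$ by joining the centre, by an edge $e_0$, to a new vertex carrying a
loop. We call this vertex the \emph{tail}. Let $E$ be the set of edges of $\hG$.
Then $b_1(\hG)=g$ and
\begin{equation}\label{eq:edges}
  \#E=3g+n-6.
\end{equation}

We use the notation of Section~\ref{sec:hollow} for the weights $w_1,\ldots,w_4$.
Given $q\in\tM$, we associate to each vertex $v$ of $\hG$ a copy of $\PP^1$, with
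coordinate $x$, and a $k$-differential $\eta_v$. To each half-edge $h$ at $v$ we
associate a point of this $\PP^1$ and a local coordinate $u_h$ there.
\begin{itemize}
\item At a trivalent vertex of $G$, the points are $0,1,\infty$, with coordinates
$\pm x$, $\pm(1-x)$, $\pm1/x$. If the first two half-edges carry the integers $a,b$, then
$\eta_v=\pm x^{a-k}(1-x)^{b-k}dx^k$.
\item At the centre, $h_0,\ldots,h_4$ lie at $0,q_1,\ldots,q_4$, with coordinates
$\pm x$ and $\pm(x-q_j)$, while $e_0$ is attached at $\infty$, with coordinate $1/x$.
Here $\eta_v=\pm x^{w_0}\prod_{j=1}^4(x-q_j)^{w_j}dx^k$.
\item At the tail, the loop is attached at $0$ and $\infty$, with coordinates $x$ and
$1/x$, while $e_0$ is attached at $1$, with coordinate $\log x$.
Here $\eta_v=\pm(dx/x)^k$.
\end{itemize}
Set $\kappa_h=0$ on the loop, and $\kappa_h=k$ and $-k$ on the halves of $e_0$ at the
tail and the centre, respectively. Then, near the point of any half-edge $h$ at $v$,
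we can write
\begin{equation}\label{eq:local}
  \eta_v=c_h\,u_h^{\kappa_h}\,e^{\ell_h(u_h)}\,(du_h/u_h)^k,
  \qquad c_h\neq0,\quad \ell_h(0)=0,
\end{equation}
where $c_h$ and $\ell_h$ are holomorphic in $q$. Note that $\ell_h=0$ for the three
half-edges at the tail. Orient each edge $e=(h,h')$ and put
\[
  \kappa_e=\kappa_h,\qquad c_e=(-1)^kc_h/c_{h'}.
\]
All these data commute with complex conjugation, so $c_e(q^*)$ is real.
For the loop, $c_e=1$.

\begin{definition}
A model is \emph{positive} if the signs above can be chosen so that $c_e(q^*)>0$ for
all $e\in E$. In that case we fix such a choice and let $\log c_e\colon\tM\to\CC$ be
the branch that is real at $q^*$.
\end{definition}

\begin{remark}\label{rem:signs}
There are two easy ways to change the sign of one $c_e$ without affecting the others.
If $\kappa_e$ is odd, we may replace $u_h$ by $-u_h$.
If $e$ is separating, we may negate all the $\eta_v$ on one side of it.
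In particular, $e_0$ is never an obstacle to positivity.
\end{remark}

\subsection{Plumbing coordinates}

Let $U\subset\tM$ be an open Teichm\"uller ball centred at $q^*$, of any finite radius.
It is contractible, relatively compact and $\rho_0$-invariant.
Choose $r>0$ such that, for $q$ near the closure of $U$, the discs $|u_h|<2r$ on each
$\PP^1$ are disjoint. For $t\in\Delta^E$, where $\Delta\subset\CC$ is a small disc
about $0$, define a stable $n$-pointed curve $X_{q,t}$ of genus $g$ as follows.
For each edge $e=(h,h')$, remove the discs $|u_h|,|u_{h'}|\leq|t_e|/2r$ and glue the
remaining annuli by
\[
  u_hu_{h'}=t_e
\]
to form a \emph{neck}. If $t_e=0$, form a node instead. The legs give the marked points.

Recall (\cite{HK}, see also \cite{Hi}) that the quotient of $\T_{g,n}$ by the group
$\ZZ^E$ of Dehn twists about the necks is open in a complex manifold, which
parametrises marked stable curves in which some of the necks may be pinched.
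The locus where all of them are pinched is $\tM$. The family $X_{q,t}$ defines a
holomorphic map to this manifold, which is the identity on $t=0$ and is a local
isomorphism at those points. As $U$ is relatively compact, the map is an open
embedding of $U\times\Delta^E$ once $\Delta$ is small enough.
Writing $t_e=\exp z_e$, it lifts to a holomorphic open embedding
\begin{equation}\label{eq:Psi}
  \Psi\colon U\times\{z\in\CC^E\mid \exp z_e\in\Delta\text{ for all }e\}\to\T_{g,n},
\end{equation}
under which $z_e\mapsto z_e+2\pi i$ becomes the Dehn twist about the neck $e$.

The curve $X_{\rho_0q,\bar t}$ is the complex conjugate of $X_{q,t}$, by an
identification that is continuous in $(q,t)$. For $q=q^*$ and $z$ real, we thus get an
anti-holomorphic involution of the curve, which fixes the marked points and preserves
each neck. Let $\rho$ be its mapping class. Then $\rho$ conjugates the twist about each
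neck to its inverse. Since the domain of $\Psi$ is connected, we also have
\begin{equation}\label{eq:conj}
  \Psi(\rho_0q,\bar z)=\rho\,\Psi(q,z)
\end{equation}
for all $(q,z)$.

\subsection{Equations for the stratum}

Suppose that $G$ is positive. Choose a basis $\gamma_1,\ldots,\gamma_{g-1}$ of
$H_1(G;\ZZ)$ and let $\gamma_0$ be the loop, oriented so that its first half-edge is
at $x=0$. Write $\gamma_i=\sum_e\gamma_{ie}\,e$. Define maps to $\CC^{g-1}$ by
\[
  A(z)_i=\sum_{e}\gamma_{ie}\kappa_ez_e,\qquad
  C(q)_i=\sum_{e}\gamma_{ie}\log c_e(q),\qquad 1\leq i\leq g-1.
\]
Equations of the following shape are familiar from the study of double ramification
loci (cf.~\cite{HS}). We derive them directly, as we need to control both the real
structure and the contribution of the tail.

\begin{lemma}\label{lem:equations}
After shrinking $\Delta$, there is a holomorphic map
$R\colon U\times\Delta^E\to\CC\times\CC^{g-1}$, with $R(q,0)=0$ and
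$R(\rho_0q,\bar t)=\overline{R(q,t)}$, such that $\Psi(q,z)$ lies in a primitive
component of $\PT$ whenever
\begin{equation}\label{eq:equations}
  \bigl(s(q),\,A(z)+C(q)\bigr)+R(q,\exp z)=0.
\end{equation}
\end{lemma}

\begin{proof}
The smooth curve $X=X_{q,t}$ is covered by open sets $Y_v$, one for each vertex, which
overlap in the necks. The differential $\eta_v$ is well defined on $Y_v$, because at
the tail it matches across the loop. It has the prescribed orders at the marked points
and no other zeros or poles on $Y_v$. By \eqref{eq:local}, on the neck of an edge
$e=(h,h')$ from $v$ to $v'$ we have $\eta_v/\eta_{v'}=\exp\varphi_e$, where
\begin{equation}\label{eq:cocycle}
  \varphi_e=\log c_e+\kappa_ez_e+\ell_h(u_h)-\ell_{h'}(u_{h'}).
\end{equation}
For the loop, $\varphi_e=0$.

Suppose that the class of the cocycle $(\varphi_e)$ in $H^1(X,\mathcal O)$ vanishes.
Then $\varphi_e=f_{v'}-f_v$ for holomorphic functions $f_v$ on $Y_v$, and
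\begin{equation}\label{eq:eta}
  \eta=e^{f_v}\eta_v\quad\text{on $Y_v$}
\end{equation}
defines a $k$-differential of type $\mu$ on $X$. Its winding number along the circle
$|u_h|=r$ is $\kappa_h$, so it is primitive by $4^\circ$ of Definition~\ref{def:model}.
It remains to express the vanishing of this class in the form \eqref{eq:equations}.

The sections of the dualising sheaves of the curves $X_{q,t}$ form a holomorphic vector
bundle of rank $g$. Taking periods around the necks maps each fibre to $H_1(\hG;\CC)$.
This is an isomorphism for $t=0$, as all components are then rational, and hence also
for small $t$. So there is a holomorphically varying basis $\omega_0,\ldots,\omega_{g-1}$ with
\[
  \frac1{2\pi i}\oint_{|u_h|=r}\omega_j=\gamma_{je}\qquad\text{for all $e=(h,h')$}.
\]
By Serre duality, the class of $(\varphi_e)$ vanishes if and only if
$\sum_e\oint_{|u_h|=r}\varphi_e\omega_j=0$ for all $j$.
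The circles $|u_h|=r$ and $|u_{h'}|=r$ have opposite orientations in the neck, so this says
\begin{equation}\label{eq:serre}
  \sum_e\gamma_{je}(\log c_e+\kappa_ez_e)+N_j(q,t)=0,
  \qquad
  N_j=\sum_h\frac1{2\pi i}\oint_{|u_h|=r}\ell_h\,\omega_j,
\end{equation}
where $h$ runs over both halves of every edge.
The functions $N_j$ are holomorphic on $U\times\Delta^E$ and commute with conjugation.
If $t_e=0$, then the two terms of $N_j$ coming from $e$ vanish, because $\ell_h(0)=0$ and
$\omega_j$ has at most simple poles. In particular $N_j(q,0)=0$.
Setting $R_j=N_j$ for $j\geq1$ gives the last $g-1$ equations.

For $j=0$, equation \eqref{eq:serre} is just $N_0=0$. Write $t_0=t_{e_0}$.
When $t_0=0$, the form $\omega_0$ is $dx/x$ on the tail and zero elsewhere, so $N_0=0$.
Thus $N_0/t_0$ is holomorphic. We claim that it equals $s(q)$ at $t=0$.
To see this, set all the other $t_e$ to zero, so that only the half $h$ of $e_0$ at the
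centre contributes to $N_0$. Let $u$ and $u'$ be the coordinates of $e_0$ at the tail
and the centre, so that $uu'=t_0$. On the total space of this neck,
\[
  \omega_0=\bigl(u+uu'H(u,u')\bigr)\,du/u
\]
for some holomorphic $H$, since $\omega_0$ restricts to $du$ on $u'=0$ and to zero on $u=0$.
Using $du/u=-du'/u'$, we get
\[
  \frac{N_0}{t_0}=-\frac1{2\pi i}\oint_{|u'|=r}\ell_h(u')
  \Bigl(\frac1{u'}+H\bigl(t_0/u',u'\bigr)\Bigr)\frac{du'}{u'},
\]
which tends to $-\ell_h'(0)$ as $t_0\to0$.
But $\ell_h(u')=\sum_{j=1}^4w_j\log(1-q_ju')$, so $-\ell_h'(0)=s(q)$, as claimed.
Hence we may take $R_0=N_0/t_0-s(q)$.
\end{proof}

\subsection{Inducing the hollow interval}

\begin{proposition}\label{pp:induce}
If there is a positive model of type $\mu$, then $\PT$ has a primitive component
$P$ that is not aspherical. Moreover, $P$ contains a point $\Psi(q,z)$ satisfying
\eqref{eq:equations}, with $\rho_0q=q$ and $z$ real.
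\end{proposition}

\begin{proof}
We first consider the linear map $A$. It is surjective, because no non-zero cycle of
$G$ is supported on edges with $\kappa_e=0$. So $V=\ker A$ has dimension $d-2$, by
\eqref{eq:dim} and \eqref{eq:edges}. As $V$ is defined over $\QQ$, the group
$\Lambda=V\cap(2\pi i\ZZ)^E$ is a lattice in $iV_\RR$, where $V_\RR=V\cap\RR^E$.
We regard $\Lambda$ as a group of multitwists.
Let $J\colon\CC^{g-1}\to\CC^E$ be a right inverse of $A$ with real coefficients.
For an edge $e$ of $G$ from $v$ to $v'$ with $\kappa_e\neq0$, put
$p_e=(\hgt(v)-\hgt(v'))/\kappa_e$, and put $p_e=1$ for all other $e\in E$.
Then all $p_e$ are positive, and $p\in V_\RR$ because $(\kappa_ep_e)$ is a coboundary on $G$.

Choose a connected, relatively compact, $\rho_0$-invariant open set $W\subset\tB$
containing $\sigma(S^2)$. For small $\delta>0$, moving $q_4$ by $\xi_0/w_4$ defines an
open embedding $(b,\xi_0)\mapsto q(b,\xi_0)$ of $W\times\{|\xi_0|<\delta\}$ onto a
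relatively compact subset of $\tM$, with $s(q(b,\xi_0))=\xi_0$.
Take the ball $U$ large enough to contain the closure of this subset.
Let $Z=\{\zeta\in V\mid \|\Re\zeta\|<1\}$. For $b\in W$, $\zeta\in Z$ and
$\xi=(\xi_0,\xi')\in\CC\times\CC^{g-1}$ with $\|\xi\|<\delta$, put
\begin{equation}\label{eq:chart}
  q=q(b,\xi_0),\qquad z=-Tp+\zeta+J\bigl(\xi'-C(q)\bigr),
\end{equation}
where $T$ is a large real constant. Since $A(z)+C(q)=\xi'$, the map
$(b,\zeta,\xi)\mapsto(q,z)$ is an open embedding. It commutes with conjugation.
Furthermore, $\exp z\to0$ uniformly as $T\to\infty$, so for large $T$ its image lies in
the domain of $\Psi$.

In these coordinates, \eqref{eq:equations} becomes
\[
  \xi=-R(q,\exp z).
\]
The right hand side is holomorphic in $(b,\zeta,\xi)$ and tends to zero uniformly as
$T\to\infty$. By the Cauchy estimates, for large $T$ it is a contraction of the ball
$\|\xi\|\leq\delta/2$, uniformly in $(b,\zeta)$. Hence there is a unique solution
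$\xi(b,\zeta)$ in this ball, and it is holomorphic. By uniqueness, it commutes with
conjugation and is unchanged when $\zeta$ is translated by $\Lambda$.
Substituting it in \eqref{eq:chart} and applying $\Psi$, we obtain an injective
holomorphic immersion
\[
  \Phi\colon W\times Z\to\T_{g,n},
\]
which is $\Lambda$-equivariant and, by \eqref{eq:conj}, satisfies
$\Phi(\rho_0b,\bar\zeta)=\rho\,\Phi(b,\zeta)$.

By Lemma~\ref{lem:equations}, the image of $\Phi$ lies in a primitive component $P$,
which is then preserved by $\Lambda$ and $\rho$. Both $W\times Z$ and $P$ have complex
dimension $d$, so $\Phi$ is an open embedding into $P$. As it is injective,
\[
  \Phi^{-1}(P^\rho)=W^{\rho_0}\times(Z\cap V_\RR).
\]
Now define $F\colon S^2\times iV_\RR\to P$ by $F(y,\zeta)=\Phi(\sigma(y),\zeta)$.
By Proposition~\ref{pp:sphere}, it meets $P^\rho$ only at $(y^*,0)$ and does so
transversally. Thus $P$ is not aspherical, by Proposition~\ref{pp:obstruction}.
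The point $F(y^*,0)$ gives the last assertion.
\end{proof}

\section{Main results}

\subsection{Constructing models}

There are two operations on a leg of order $m$ in a model. They are the graph versions
of the surgeries of breaking up a zero and bubbling a handle in \cite{KZ2}.
We describe a trivalent vertex by its three integers $\kappa_h$, placed at $0,1,\infty$
in that order.
\begin{itemize}
\item \emph{Splitting.} Given integers with $m'+m''=m$, join the leg to the last
half-edge of a new vertex $(m'+k,\,m''+k,\,-m-k)$. This replaces it by legs of orders
$m'$ and $m''$.
\item \emph{Bubbling.} Given non-zero integers $a,b$ of the same sign with $a+b=m+2k$,
take new vertices $(a,\,b,\,-m-k)$ and $(-a,\,-b,\,m+3k)$. Join them by two edges,
matching $0$ with $0$ and $1$ with $1$, and join the leg to the last half-edge of the
first vertex. This replaces it by a leg of order $m+2k$ and increases $g$ by one.
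\end{itemize}
Bubbling is possible, with $a=\pm1$, whenever $|m+2k|\geq2$.

\begin{lemma}\label{lem:operations}
Splitting and bubbling preserve conditions $1^\circ$--$3^\circ$ of
Definition~\ref{def:model}, condition $4^\circ$, and positivity.
In a bubble, we may use the coordinates $x$ and $1-x$ at both ends of the two parallel edges.
\end{lemma}

\begin{proof}
Conditions $1^\circ$, $2^\circ$ and $4^\circ$ are clear. The only new cycle consists of
the two parallel edges of a bubble. Since $a,b$ are non-zero and have the same sign,
the height function extends and $3^\circ$ holds.
Use the stated coordinates, and the sign $+$ for $\eta_v$, at both vertices of a bubble.
Then $c_h=1$ at $x=0$ and $c_h=(-1)^k$ at $x=1$, so $c_e=(-1)^k$ on both parallel edges.
Multiplying the second differential by $(-1)^k$ makes both positive.
All other new edges are separating, so Remark~\ref{rem:signs} applies to them.
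\end{proof}

\begin{example}\label{ex:core}
For every $k\geq2$, there is a positive model of type $(6k)$, that is, of genus four.
It has two trivalent vertices $v_1,v_2$, joined by one edge, and each of them is joined
to the centre by two edges. The table gives $\kappa_h$ for the half-edge at the
first-named vertex, and the heights of $v_1$, $v_2$ and the centre.
\[
\begin{array}{c|ccc|c}
 & v_1\text{ to centre} & v_2\text{ to centre} & v_1\text{ to }v_2 & \hgt\\ \hline
 k\text{ even} & 1,\ k-1 & 1,\ k-1 & 0 & 1,\ 1,\ 0\\
 k\text{ odd}  & 1,\ k-2 & 1,\ k   & 1 & 2,\ 1,\ 0
\end{array}
\]
In both cases, the four edges to the centre carry positive odd integers with sum $2k$.
So $w_1,\ldots,w_4$ are negative with sum $-6k$, and $h_0$ is a leg of order $6k$.
For positivity, first choose the sign of $\eta_{v_2}$ to deal with the edge $v_1v_2$,
and then apply Remark~\ref{rem:signs} to the four odd edges.
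\end{example}

\begin{example}\label{ex:three}
For $k=2$, there is a positive model of type $(3,2,1,1,1)$, that is, of genus three.
Take vertices $v_1,v_2$ of the form $(1,1,0)$, joined along their last half-edges, and
vertices $v_3,v_4$ of the form $(-1,-1,4)$, each joined to both $v_1$ and $v_2$.
The last half-edge of $v_3$ is a leg of order $2$. That of $v_4$ is joined to the
half-edge $h_0$ of a centre with $(w_0,\ldots,w_4)=(-6,3,1,1,1)$.
The heights of $v_1,\ldots,v_4$ and the centre are $2,2,1,1,0$.
Positivity follows as in Example~\ref{ex:core}.
\end{example}

\subsection{Non-aspherical components}

\begin{theorem}\label{thm:exist}
Let $k\geq2$. The stratum $\Str$ has a primitive component that is not aspherical
in each of the following cases.
\begin{enumerate}
\item $g\geq4$ and $\mu$ is arbitrary.
\item $g\geq1$ and $\mu$ has at least four poles, or has at least four zeros and poles of
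total order at least two. For $g=1$, we also assume $\gcd(k,m_1,\ldots,m_n)=1$.
\item $k=2$, $g=3$ and $\mu=(1^8)$.
\end{enumerate}
Furthermore, if $g\geq5$, $k$ is odd and all $m_i$ are even, then there is such a
component for each value of the Arf invariant.
\end{theorem}

\begin{proof}
By Proposition~\ref{pp:induce}, we need a positive model of type $\mu$, and we construct
it using Lemma~\ref{lem:operations}.
For $1^\circ$, start from Example~\ref{ex:core} and bubble $g-4$ times, to get a leg of
order $k(2g-2)$. Then split it repeatedly into legs of orders $m_1,\ldots,m_n$.
For $3^\circ$, split the legs of Example~\ref{ex:three}.

For $2^\circ$, divide the poles (respectively, the zeros) into four non-empty groups,
and let $w_1,\ldots,w_4$ be the sums of the $m_i$ in each group. Start from the graph that
consists of the centre and five legs. Bubble the leg $h_0$ repeatedly, $g-1$ times in all,
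with $a=\pm1$. The successive new orders are $w_0+2kj$, for $1\leq j\leq g-1$, and
$w_0+2k(g-1)$ is the sum of the remaining $m_i$. If the groups consist of poles, these
orders are all at least $2$. If they consist of zeros, the orders are all at most $-2$,
by assumption. So the bubblings are possible. Now split the five legs to obtain type $\mu$.
Condition $4^\circ$ holds because $a=\pm1$ when $g\geq2$, and by assumption when $g=1$.

For the last claim, carry out the construction for $1^\circ$ twice, with $a=1$ and with
$a=2$ in the last bubbling, making all earlier choices in the same way.
In each case, consider the real point $(X,\eta)$ given by Proposition~\ref{pp:induce}.
The curve $X$ consists of a piece $Y$ of genus $g-1$, coming from the graph before the
last bubbling, the last bubble, which has genus one, and a piece of genus zero.

Let $\mathsf a$ be the core of the neck of the last bubble at $x=0$, so that
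$\wind(\mathsf a)=\pm a$. Since $z$ is real, all $t_e$ are positive. Hence, for the
coordinates in Lemma~\ref{lem:operations}, the real segments $0<x<1$ at the two vertices
of the bubble join up to form a circle $\mathsf b$. It crosses $\mathsf a$ once, avoids the
marked points and is fixed pointwise by the anti-holomorphic involution of $X$.
This involution preserves the divisor of $\eta$, so we may rescale $\eta$ to be real.
Then $\eta(\mathsf b')$ is real and $\wind(\mathsf b)=0$.
Thus the last bubble contributes $a+1$ to \eqref{eq:arf}.

It remains to see that $Y$ makes the same contribution in both cases.
Cut a curve $c$ in $Y$ into arcs, each lying in some $Y_v$, at points of the necks.
By \eqref{eq:eta}, the number $2\pi\wind(c)$ is the sum of the variations of
$\arg\eta_v(c')$ along the arcs and of the terms $\Im(f_v-f_{v'})=\mp\Im\varphi_e$ at the cuts.
Written in terms of $\eta_v$ and $\varphi_e$, this sum makes sense for all $(q,z)$,
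whether or not \eqref{eq:equations} holds. It is continuous and lies in $2\pi\ZZ$,
because $\exp\varphi_e=\eta_v/\eta_{v'}$, so it is constant. By \eqref{eq:cocycle}, it
involves only the data on $Y$, which agree in the two cases.
Hence the two Arf invariants differ.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:class}
Let $k\geq2$ and $g\geq5$. If $k=3$, assume that $\mu$ is not among the exceptions in
\cite{AA}. Then a primitive component of $\Str$ is aspherical if and only if it is
hyperelliptic.
\end{theorem}

\begin{proof}
Hyperelliptic components are aspherical by Lemma~\ref{lem:hyp}.
Hence the components provided by Theorem~\ref{thm:exist} are not hyperelliptic.
There is always at least one of them, and there are at least two when $k$ is odd and
all $m_i$ are even. By Theorem~\ref{thm:components}, there are no other primitive
non-hyperelliptic components.
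\end{proof}

\begin{corollary}\label{cor:principal}
For $g\geq2$, the stratum $\Omega^2(1^{4g-4})$ of holomorphic quadratic differentials
with simple zeros is aspherical if and only if $g=2$.
\end{corollary}

\begin{proof}
The stratum is Zariski open in a vector bundle over the moduli space of curves, and so
is connected. It is hyperelliptic for $g=2$. For $g\geq3$, apply $1^\circ$ or $3^\circ$ of
Theorem~\ref{thm:exist}.
\end{proof}

\begin{remark}\label{rem:open}
Among the strata of quadratic differentials of genus four with at most simple poles,
only those of types $(12)$, $(9,3)$, $(6,6)$, $(6,3,3)$ and $(3,3,3,3)$ have more than one
primitive non-hyperelliptic component, and these have two (\cite{La},\cite{CM}).
So Theorem~\ref{thm:exist} leaves at most five such components undecided.
It leaves more cases open in genus one, two and three.
Also, while our proof shows that $\pi_j\neq0$ for some $2\leq j\leq d$, it does not
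identify $j$. Holomorphic $1$-forms and their powers are not treated here;
for them, \eqref{eq:dim} fails.
\end{remark}

\section{Stability conditions for marked surfaces}

We now specialise to $k=2$ and simple zeros. Let $\surf$ be an \emph{unpunctured marked
surface}, that is, a compact connected oriented surface of genus $g$ with $b\geq1$
boundary components, carrying $n_1,\ldots,n_b\geq1$ marked points, respectively.
We exclude discs with fewer than four marked points. A triangulation of $\surf$
determines a quiver with potential. Let $\mathcal D(\surf)$ be the finite-dimensional
derived category of its CY-$3$ Ginzburg algebra, and let $\Stab(\surf)$ be the component
of the space of stability conditions on $\mathcal D(\surf)$ that contains those with the
canonical heart. Put
\[
  \mu_\surf=(1^\nu,\,-n_1-2,\ldots,-n_b-2),\qquad \nu=4g-4+\sum_{i=1}^b(n_i+2).
\]
The stratum $\Omega^2(\mu_\surf)$ is connected because, once the poles are labelled, it is
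Zariski open in a vector bundle over the moduli stack of $b$-pointed curves.

\begin{theorem}[Bridgeland-Smith \cite{BS}, King-Qiu \cite{KQ2}]\label{thm:BSKQ}
The space $\Stab(\surf)$ is simply connected and is an orbifold covering of
$\Omega^2(\mu_\surf)$.
\end{theorem}

\begin{theorem}\label{thm:stab}
The space $\Stab(\surf)$ is contractible if and only if either $g=0$, or $\surf$ is a
torus with one boundary component and one marked point.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:BSKQ}, we must decide when $\Omega^2(\mu_\surf)$ is aspherical.
If $g=0$, then $\mathcal P^2(\mu_\surf)$ is the whole of Teichm\"uller space, so it is.
If $g\geq1$, then $\nu\geq4$ unless $g=b=n_1=1$. When $\nu\geq4$, the stratum is not
aspherical, by $2^\circ$ of Theorem~\ref{thm:exist}.

In the remaining case, $\mu_\surf=(1,1,1,-3)$. A point of the projectivised stratum is an
elliptic curve with a function $y$, up to scale, that has a triple pole at the origin and
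three simple zeros. Choosing a non-zero holomorphic $1$-form fixes the scale of $y$ and
gives a unique equation
\[
  y^2+a_1xy+a_3y=x^3+a_4x+a_6,
\]
for which the form is $dx/(2y+a_1x+a_3)$. The conditions on $(a_1,a_3,a_4,a_6)\in\CC^4$ are
that this curve is smooth and transverse to the line $y=0$. They define the complement of
the discriminant in the miniversal deformation of the boundary singularity $F_4$.
By Arnold \cite{Ar}, this is the regular orbit space of the Weyl group of type $F_4$,
which is aspherical by Deligne \cite{De}. Since the bundle of holomorphic $1$-forms is
trivial over Teichm\"uller space, this complement is covered by $P\times\CC^*$, for a
component $P$ of $\mathcal P^2(\mu_\surf)$. Hence $P$ is aspherical, as required.
\end{proof}

\begin{thebibliography}{BCGGM}

\bibitem[AA]{AA} P.~Apisa and J.~Aygun,
Components of strata of $k$-differentials and their orbit closures,
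arXiv:2604.26177.

\bibitem[Ar]{Ar} V.~I.~Arnold,
Critical points of functions on a manifold with boundary, the simple Lie groups
$B_k$, $C_k$, $F_4$ and singularities of evolutes,
\emph{Russian Math. Surveys} 33:5 (1978), 99--116.

\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller,
Strata of $k$-differentials,
\emph{Algebr. Geom.} 6 (2019), 196--233.

\bibitem[BS]{BS} T.~Bridgeland and I.~Smith,
Quadratic differentials as stability conditions,
\emph{Publ. Math. IH\'ES} 121 (2015), 155--278.

\bibitem[CG]{CG} D.~Chen and Q.~Gendron,
Towards a classification of connected components of the strata of $k$-differentials,
\emph{Doc. Math.} 27 (2022), 1031--1100.

\bibitem[CHQY1]{CHQY1} D.~Chen, J.~Huang, Y.~Qiu and F.~Yu,
Non-asphericity of strata of genus-one differentials and stability spaces,
arXiv:2606.24135.

\bibitem[CHQY2]{CHQY2} D.~Chen, J.~Huang, Y.~Qiu and F.~Yu,
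Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory,
arXiv:2612.02401.

\bibitem[CM]{CM} D.~Chen and M.~M\"oller,
Quadratic differentials in low genus: exceptional and non-varying strata,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014), 309--369.

\bibitem[De]{De} P.~Deligne,
Les immeubles des groupes de tresses g\'en\'eralis\'es,
\emph{Invent. Math.} 17 (1972), 273--302.

\bibitem[FP]{FP} G.~Farkas and R.~Pandharipande,
The moduli space of twisted canonical divisors,
\emph{J. Inst. Math. Jussieu} 17 (2018), 615--672.

\bibitem[Gi]{Gi} R.~Giannini,
About the even minimal stratum of translation surfaces in genus 4,
arXiv:2412.13936.

\bibitem[Ha]{Ha} A.~Hattori,
Topology of $\CC^n$ minus a finite number of affine hyperplanes in general position,
\emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 22 (1975), 205--219.

\bibitem[Hi]{Hi} V.~Hinich,
Plumbing coordinates on Teichm\"uller space: a counterexample,
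arXiv:math/0606240.

\bibitem[HS]{HS} D.~Holmes and J.~Schmitt,
Infinitesimal structure of the pluricanonical double ramification locus,
\emph{Compos. Math.} 157 (2021), 2280--2337.

\bibitem[HK]{HK} J.~H.~Hubbard and S.~Koch,
An analytic construction of the Deligne-Mumford compactification of the moduli space of curves,
\emph{J. Differential Geom.} 98 (2014), 261--313.

\bibitem[J]{J} D.~Johnson,
Spin structures and quadratic forms on surfaces,
\emph{J. London Math. Soc.} 22 (1980), 365--373.

\bibitem[KQ1]{KQ1} A.~King and Y.~Qiu,
Exchange graphs and Ext quivers,
\emph{Adv. Math.} 285 (2015), 1106--1154.

\bibitem[KQ2]{KQ2} A.~King and Y.~Qiu,
Cluster exchange groupoids and framed quadratic differentials,
\emph{Invent. Math.} 220 (2020), 479--523.

\bibitem[KZ1]{KZ1} M.~Kontsevich and A.~Zorich,
Lyapunov exponents and Hodge theory,
arXiv:hep-th/9701164.

\bibitem[KZ2]{KZ2} M.~Kontsevich and A.~Zorich,
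Connected components of the moduli spaces of Abelian differentials with prescribed singularities,
\emph{Invent. Math.} 153 (2003), 631--678.

\bibitem[La]{La} E.~Lanneau,
Connected components of the strata of the moduli spaces of quadratic differentials,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 1--56.

\bibitem[LM]{LM} E.~Looijenga and G.~Mondello,
The fine structure of Kontsevich-Zorich strata for genus 3,
arXiv:1208.4279.

\bibitem[Sa]{Sa} M.~Salvetti,
Topology of the complement of real hyperplanes in $\CC^N$,
\emph{Invent. Math.} 88 (1987), 603--618.

\bibitem[Sc]{Sc} J.~Schmitt,
Dimension theory of the moduli space of twisted $k$-differentials,
\emph{Doc. Math.} 23 (2018), 871--894.

\bibitem[Y]{Y} M.~Yoshinaga,
A construction of homotopically non-trivial embedded spheres for hyperplane arrangement complements,
preprint (2024).

\end{thebibliography}

\end{document}
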